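# The Galois group of local convolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic $p$, the Thom–Sebastiani theorem expresses vanishing cycles as a local convolution of Galois representations, formed with a one-dimensional group law. We prove that for every formal group law $G$ this convolution is the tensor product of representations of a profinite group $\Pi_G$, independent of $\ell$. This restores the classical form of the theorem, on spaces whose rank is the Milnor number. The additive case is due to Laumon. If $G$ has finite height $h$, then $\Pi_G$ maps onto the norm one Morava stabilizer group of height $h+1$, and has the mod $p$ cohomology of a sphere of dimension $h+1$. We deduce that the convolution category determines $G$. In the last section we show that convolution makes the local Langlands correspondence for a quaternion algebra into a tensor functor.

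**Contents**

0. Introduction
1. Review of the Fourier transform on Banach–Colmez spaces
2. The local Fourier transform
3. Application to Thom–Sebastiani type theorems
4. Dependence on the group law
5. The Lubin–Tate case

## 0. Introduction

For two holomorphic germs $f$, $g$ with isolated critical points, Sebastiani and Thom [ST] constructed an isomorphism of groups of vanishing cycles, compatible with monodromy:
$$\Phi(f)\otimes\Phi(g)\simeq\Phi(f\oplus g).\tag{0.1}$$
Now let $k$ be an algebraically closed field of characteristic $p>0$, let $\ell\ne p$ be a prime, and let $I$ be the absolute Galois group of $k((t))$. Vanishing cycles over $k$ are $\ell$-adic representations of $I$, and (0.1) fails, even for the ranks. Following Deligne, Fu [Fu] and Illusie [Il] replaced it by
$$\Phi(f)*\Phi(g)\simeq\Phi(f\oplus g),\tag{0.2}$$
where $*$ is the *local convolution*. Illusie's theorem [Il, 4.12] also allows one to replace the sum by the law of $\mathbf G_m$ or of an elliptic curve, two cases singled out in [Il, 4.11 (c)]. The resulting product depends only on the formal group $G$, and makes sense for any one-dimensional formal group (3.1). We denote it by $*_G$. In characteristic $p$ there is one such product for each height.

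Formula (0.2) raises the question of what this product is, and how it is related to a tensor product. For the additive law, Laumon's local Fourier transform gives the answer: it turns $*$ into the tensor product of representations of $I$ of slopes $<1$ [La, 2.4.3, 2.7.2]. The tame case is studied in [Il, §5]. The other laws have no algebraic Fourier transform. The local functors of Rojas-León [RL] describe convolution on $\mathbf G_m$, but they do not give a tensor equivalence at the unit element. Our main result answers the question for all laws.

**Theorem.** *Let $G$ be a one-dimensional formal group over $k$. There is a profinite group $\Pi_G$, independent of $\ell$, with the following properties.*

(a) (3.4) *There is an equivalence of symmetric monoidal categories*
$$T:(\mathrm{Rep}(I),*_G)\longrightarrow(\mathrm{Rep}(\Pi_G),\otimes),$$
*with torsion, integral or rational coefficients, and $\operatorname{rk}T(V)=\operatorname{rk}V+\operatorname{sw}V$.*

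(b) (2.1) *If $G$ has finite height $h$, then $\Pi_G$ is an extension of $\mathrm{SL}_1(D_{h+1})$ by the absolute Galois group of a field of characteristic $p$. Here $D_{h+1}$ is the division algebra of quasi-endomorphisms of the formal group of height $h+1$.*

(c) (4.2, 4.4) *If $G$ has finite height $h$, then $H^i(\Pi_G,\mathbf F_p)$ is $\mathbf F_p$ for $i=0,h+1$, and zero otherwise. Two formal groups have equivalent convolution categories if and only if they are isomorphic.*

For the multiplicative law, (b) is an exact sequence
$$1\to\mathrm{Gal}_{k((u))}\to\Pi_G\to\mathrm{SL}_1(D_2)\to1,$$
with $D_2$ the quaternion division algebra over $\mathbf Q_p$. By (a), the representation $T\Phi(f)$ has rank the Milnor number of $f$, and satisfies (0.1) in its original form, however wild the singularities are (3.5).

There is also an arithmetic consequence. Let $G$ be the Lubin–Tate group of a $p$-adic field $E$. Then $I$ is a subgroup of the Weil group $W_E$, and $*_G$ extends to representations of $W_E$. We show that the local Langlands correspondence for the quaternion algebra over $E$ carries tensor products to convolutions (5.2). In particular, for irreducible two-dimensional representations $\sigma_1$, $\sigma_2$ of $W_E$,
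$$\sigma_1*_G\sigma_2\simeq\bigoplus_\sigma\sigma(-\tfrac12)\ \oplus\ \bigoplus_\chi\chi(-1).\tag{0.3}$$
Here $\sigma$ runs through the irreducible two-dimensional representations with $\det\sigma=\det\sigma_1\det\sigma_2$ and root number $\varepsilon(\sigma_1\otimes\sigma_2\otimes\sigma^\vee)=-1$, and $\chi$ through the characters with $\sigma_2\simeq\sigma_1^\vee\otimes\chi$.

The idea of the proof is that the dual of $G$, which does not exist as a scheme, does exist as a Banach–Colmez space. This dual has a single nonzero point, and $\Pi_G$ is the fundamental group of that point.

The Fourier transform that we use, with its inversion formula, is due to Anschütz and Le Bras [AL]. For Lubin–Tate groups they also computed the rank of the transform by Huber's Euler characteristic formula, and noticed its relation with dimensions of representations of the quaternion algebra. The rank computation in 2.5 follows their method. The presentation of the dual in 2.1 is in [FS, II.3] for $n=1$. To our knowledge, the general presentation, and cohomology computations close to 4.2, also occur in work on chromatic splitting announced by Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou. The new points are the equivalence between finite rank representations of $I$ and of $\Pi_G$, its compatibility with local convolution, and the consequences. Section 5 relies on Carayol's theorem, so it is not a new proof of the local Langlands correspondence.

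In §1 we recall the results of [AL], [FS] and [Hu2] that we need. The group $\Pi_G$ and the functor $T$ are constructed in §2, and compared with convolution in §3. The cohomology of $\Pi_G$ is computed in §4. Formula (0.3) is proved in §5.

*Conventions.* Let $L$ be a finite extension of $W(\overline{\mathbf F}_\ell)[1/\ell]$, with ring of integers $R$ and uniformizer $\lambda$. Unless otherwise stated, $\Lambda=R/\lambda^m$. For a profinite group $H$, $\mathrm{Rep}(H)$ is the category of continuous representations on finite free $\Lambda$-modules. The results for $R$ follow by passing to the limit, and those for $L$ by inverting $\ell$. We put $\operatorname{dimtot}=\operatorname{rk}+\operatorname{sw}$, where $\operatorname{sw}$ is the Swan conductor. Direct images and tensor products are derived. The letter $C$ denotes a complete algebraically closed non-archimedean field over $k$.

## 1. Review of the Fourier transform on Banach–Colmez spaces

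**1.1.** We work with v-sheaves over $S=\operatorname{Spd}k$, and with the categories $D(X)=D_{\text{ét}}(X,\Lambda)$ and the six operations of [Sch]. A rigid space is identified with its diamond, which has the same étale site.

Over a non-archimedean field $F$, we denote by $\Delta$ the open unit disc, and by $\Delta_r$ the closed disc of radius $r<1$, for $r\in|F^\times|^{\mathbf Q}$. A star means that the origin is removed.

The map $\operatorname{Spd}k((\varpi))\to S$ is surjective and cohomologically smooth, its fibres being punctured discs. So pull-back by this map is conservative, and commutes with direct images [Sch, 23.16].

**1.2.** Let $E$ be a local field with residue field $\mathbf F_q\subset k$, and let $E_n$ be its unramified extension of degree $n$. Let $G$ be the reduction to $k$ of the Lubin–Tate group of $E_n$. It has height $n[E:\mathbf Q_p]$ if $E$ is $p$-adic, and is additive otherwise. By Lazard's classification, every one-dimensional formal group over $k$ is of this form. We fix such a presentation.

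For a perfectoid space $Z$ over $k$, let $X_Z$ be the Fargues–Fontaine curve of $E$. Let $D_m$ be the endomorphism algebra of $\mathcal O(1/m)$. It is a central division algebra of degree $m$ over $E$, and $D_m^1$ denotes its norm one group. Define v-sheaves of $E$-vector spaces by
$$B(Z)=H^0(X_Z,\mathcal O(1/n)),\qquad B'(Z)=\mathrm{Ext}^1_{X_Z}(\mathcal O(1/n),\mathcal O).$$
They do not change if $(E,n)$ is replaced by $(E_n,1)$. Let $c$, $c'$ be their projections to $S$, and $i$, $i'$ their zero sections. By [FS, II.2], $c$ and $c'$ are partially proper. Let
$$j:\eta\hookrightarrow B,\qquad j':Y\hookrightarrow B'$$
be the open complements of the zero sections. We use two further facts from *loc. cit.*

(a) $B=\operatorname{Spd}k[[t]]$, and its addition $a:B\times B\to B$ is given by the law of $G$. Thus $B_F=\Delta$, and each $\Delta_r$ is a subgroup. Moreover $\eta=\operatorname{Spd}k((t))$, so $D(\eta)$ is the derived category of smooth representations of $I$.

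(b) A point $x\in\eta(C)$ defines an untilt $C^\sharp$ of $C$ over $E_n$, and isomorphisms
$$B'_C\simeq\mathbf A^1_{C^\sharp}/E_n,\qquad Y_C\simeq\Omega/E_n,$$
where $\Omega=\mathbf A^1_{C^\sharp}-E_n$ is Drinfeld's half plane.

**1.3.** The sections of an extension $0\to\mathcal O\to\mathcal E\to\mathcal O(1/n)\to0$ form an extension of $B$ by $E$. This defines an $E$-torsor on $B\times B'$. Fix a nontrivial smooth character $\psi:E\to R^\times$, and let $\mathcal L$ be the associated rank one local system. It is multiplicative in each variable. Put
$$\mathcal F(A)=\mathrm{pr}_{2!}(\mathrm{pr}_1^*A\otimes\mathcal L),\qquad\mathcal F'(A')=\mathrm{pr}_{1!}(\mathrm{pr}_2^*A'\otimes\mathcal L).$$

**Theorem 1.3.1** ([AL]). *The functor $\mathcal F:D(B)\to D(B')$ is an equivalence, and there is a canonical isomorphism $\mathcal F'\mathcal F A\simeq[-1]^*A\otimes c^*c'_!\Lambda$.*

Give $D(B)$ the symmetric monoidal structure
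$$A_1*_!A_2=a_!(A_1\boxtimes A_2).$$
Since $\mathcal L$ comes from an extension of commutative groups, the Künneth formula makes $\mathcal F$ a symmetric monoidal functor from $(D(B),*_!)$ to $(D(B'),\otimes)$.

**1.4.** We recall Huber's ramification theory [Hu2], for $\Lambda=\overline{\mathbf F}_\ell$ and discs over $C$. The closure of $\Delta_r$ in $\Delta$ contains one more point $x_r$, of rank two. Written additively, its value group is $\Gamma=\Gamma_C\oplus\mathbf Z\epsilon$, where $\Gamma_C$ is the value group of $C$ and $\epsilon>0$ is infinitesimal. We have $v(t)=-\log r-\epsilon$. Let $d:\Gamma_{\mathbf Q}\to\mathbf Q$ be the coefficient of $\epsilon$.

A finite Galois extension of the henselized residue field of $x_r$ is totally ramified. Let $u$ be an element of it whose value generates the value group modulo $\Gamma_C$. The function $\sigma\mapsto v(\sigma u/u-1)$ defines a lower numbering, and Herbrand's formula defines an upper numbering indexed by $\Gamma_{\mathbf Q}$.

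A representation $\mathcal G$ with finite image has a break decomposition $\bigoplus_{b\ge0}\mathcal G(b)$, where $\mathcal G(0)$ is the tame part. A tensor product of representations with single breaks $b\neq b'$ has the single break $\max(b,b')$. The Swan conductor is
$$\alpha_r(\mathcal G)=\sum_b d(b)\dim\mathcal G(b).$$

Let $\mathcal G$ be a local system on $\Delta_{r'}^*$, for some $r'>r$, which is trivialized by a finite cover of $\Delta_{r'}$ étale away from $0$. Then $H^*_c(\Delta_r^*,\mathcal G)$ is finite dimensional, and [Hu2, §10]
$$\chi_c(\Delta_r^*,\mathcal G)=-\operatorname{sw}_0(\mathcal G)-\alpha_r(\mathcal G).\tag{1.4.1}$$

## 2. The local Fourier transform

**Proposition 2.1.** *The v-sheaf $Y$ is the quotient of a geometric point $\operatorname{Spa}(C,\mathcal O_C)$ by a profinite group $\Pi$ acting faithfully on $C$. There is an exact sequence*
$$1\to\mathrm{Gal}_{F_n}\to\Pi\to D^1_{n+1}\to1,\tag{2.1.1}$$
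*where $F_n$ is a Galois extension of a field $k((u))$ with group $D_n^1$.*

*Proof.* Over a geometric point, an extension $\mathcal E$ of $\mathcal O(1/n)$ by $\mathcal O$ has degree one and slopes $\ge0$. So $\mathcal E\simeq\mathcal O^b\oplus\mathcal O(1/(n+1-b))$. If $b>0$ there is a nonzero map $\mathcal E\to\mathcal O$. It does not factor through $\mathcal O(1/n)$, so a multiple of it splits the extension. Thus a nonsplit extension has $\mathcal E\simeq\mathcal O(1/(n+1))$.

Conversely, a nonzero section of $\mathcal O(1/(n+1))$ vanishes nowhere, by stability. Its cokernel has rank $n$, degree one and positive slopes, hence is isomorphic to $\mathcal O(1/n)$.

Let $\mathcal M$ be the v-sheaf of exact sequences
$$0\to\mathcal O\to\mathcal O(1/(n+1))\to\mathcal O(1/n)\to0.$$
The stack of bundles which are fibrewise isomorphic to $\mathcal O(1/m)$ is the classifying stack of $D_m^\times$ [FS, III.4.5]. Hence $\mathcal M$ is a $D_{n+1}^\times$-torsor over $Y$. It is also a $D_n^\times$-torsor over the space of nonzero sections of $\mathcal O(1/(n+1))$, which is $\operatorname{Spd}k((u))$ by 1.2 (a).

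Identify the determinants of both bundles with $\mathcal O(1)$. This gives a map $\mathcal M\to E^\times$, equivariant through the reduced norms. Its fibre $\mathcal M^1$ at $1$ is a $D^1_{n+1}$-torsor over $Y$, and a $D_n^1$-torsor over $\operatorname{Spd}k((u))$.

The space $|\mathcal M^1|$ is therefore a profinite set on which $D_n^1$ acts transitively. Its quotient by $D^1_{n+1}$ is $|Y|$, which is connected by 1.2 (b). So $D^1_{n+1}$ acts transitively too. As the two actions commute, $|\mathcal M^1|$ is a torsor under a common quotient of the two groups.

The group $D_m^1$ is prosolvable, and its abelianization has order $1+q+\dots+q^{m-1}$ [Ri]. These orders are coprime for $m=n$ and $m=n+1$. So the common quotient is trivial. Hence $\mathcal M^1$ is the spectrum of the completed perfection of a Galois extension $F_n$ of $k((u))$ with group $D_n^1$.

It follows that $Y=\mathcal M^1/D^1_{n+1}$ is a quasi-separated diamond with one point. By [Sch, 21.9] it has the stated form. The connected torsor $\mathcal M^1\to Y$ gives (2.1.1). ∎

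Étale sheaves on $Y$ are thus smooth representations of $\Pi$. We write $\Pi=\Pi_G$. It follows from 3.4 that, up to isomorphism, this group does not depend on the presentation of $G$.

**Lemma 2.2.** *We have $c_*j_!=0$. For $V_1,V_2\in\mathrm{Rep}(I)$, we also have $(c\times c)_*(j_!V_1\boxtimes j_!V_2)=0$.*

*Proof.* By 1.1 we may pull back to $k((\varpi))$. The direct image from $\Delta$ is then the derived limit of the direct images from the $\Delta_r$. So it suffices to show that $R\Gamma(\Delta_{r,C},j_!A)=0$ for $A\in D(\eta)$.

This functor has finite cohomological dimension and commutes with filtered colimits. We may therefore assume that $A$ is a module on which $I$ acts through a finite quotient $H=\mathrm{Gal}(k((u))/k((t)))$. The corresponding cover $\Delta'$ of $\Delta_{r,C}$ is a closed disc, with a single point over $0$, and
$$R\Gamma(\Delta_{r,C},j_!A)=R\Gamma(H,R\Gamma(\Delta',j_!A)).$$
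On $\Delta'$ the module $A$ is constant, and a disc has the cohomology of its centre. So the right hand side vanishes.

The second assertion is proved in the same way, using that a bidisc, its two axes and its centre all have the cohomology of a point. ∎

Call an object of $D(B)$ *constant* if it comes from $D(S)$. By 2.2, $c_*A\simeq i^*A$ for every $A\in D(B)$. So the adjunction map fits into a distinguished triangle
$$c^*i^*A\to A\to j_!\phi(A)\to,\tag{2.2.1}$$
which defines $\phi(A)\in D(\eta)$. Again by 2.2, there is no nonzero map from a constant object to an object in the image of $j_!$. Hence $j_!$ identifies $D(\eta)$ with the quotient of $D(B)$ by the constant objects, and $\phi$ is the quotient functor.

**Lemma 2.3.** *Let $\xi\in Y(C)$, and let $\mathcal L_\xi$ be the corresponding local system on $\Delta=B_C$. Then $R\Gamma_c(\Delta_r,\mathcal L_\xi)=0$ for $r$ close to $1$.*

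*Proof.* We may assume that $\Lambda$ is a field. The total space of the $E$-torsor defining $\mathcal L_\xi$ is the space of sections of $\mathcal O(1/(n+1))$. This is an open disc, hence connected. So $\mathcal L_\xi$ is nontrivial on $\Delta$, and therefore on $\Delta_r$ for $r$ close to $1$.

Put $H=R\Gamma_c(\Delta_r,\mathcal L_\xi)$. On $\Delta_r\times\Delta_r$ we have $a^*\mathcal L_\xi\simeq\mathcal L_\xi\boxtimes\mathcal L_\xi$. Apply $\mathrm{pr}_{2!}$, using the automorphism $(a,\mathrm{pr}_2)$ on the left hand side. We find that the constant complex $H$ on $\Delta_r$ is isomorphic to $H\otimes\mathcal L_\xi$. Hence $H=0$. ∎

**Proposition 2.4.** *The functor*
$$T=j'^*\mathcal F j_![1]:D(\eta)\to D(Y)$$
*is an equivalence.*

*Proof.* By 2.3, $\mathcal F(\Lambda)=i'_*c_!\Lambda$, and $c_!\Lambda$ is invertible. By the projection formula, $\mathcal F$ maps the constant objects onto the objects supported on the zero section. By 1.3.1 it induces an equivalence of the quotient categories, which are $D(\eta)$ and $D(Y)$. ∎

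**Theorem 2.5.** *The functor $T$ induces an equivalence $\mathrm{Rep}(I)\simeq\mathrm{Rep}(\Pi_G)$, compatible with change of $\Lambda$, and*
$$\operatorname{rk}T(V)=\operatorname{dimtot}V.$$

*Proof.* We take $\Lambda=\overline{\mathbf F}_\ell$ in the first three steps.

*Step 1. Closed discs.* Let $V\in\mathrm{Rep}(I)$ be irreducible, of slope $s$. Let $\xi\in Y(C)$, and put $\mathcal G=V\otimes\mathcal L_\xi$ on $\Delta^*$. Take $r$ as in 2.3. The sheaf $\mathcal L_\xi$ has finite monodromy on each closed disc, so 1.4 applies. By 2.3 and (1.4.1), its break $b$ at $x_r$ satisfies $d(b)=1$. In particular $b>0$.

Let $k((u))/k((t))$ be a finite Galois extension of degree $e$ which trivializes $V$. It defines a cover of discs with the same ramification filtration over $0$. So $\operatorname{sw}_0(\mathcal G)=\operatorname{sw}V$. The cover has a single point over $x_r$, where
$$v(u)=v(t)/e,\qquad v(\sigma u/u-1)=\operatorname{ord}_u(\sigma u/u-1)\,v(u).$$
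Hence $V$ has the single break $s\,v(t)$ at $x_r$.

We have $d(s\,v(t))=-s\le0$, so $s\,v(t)\neq b$. Thus $\mathcal G$ has the single break $\max(b,s\,v(t))>0$ at $x_r$. By (1.4.1),
$$\chi_c(\Delta_r^*,\mathcal G)=\begin{cases}-\operatorname{dimtot}V&\text{if }b>s\,v(t),\\ 0&\text{if }b<s\,v(t).\end{cases}$$
The group $H^0_c(\Delta^*_r,\mathcal G)$ is zero. So is $H^2_c(\Delta^*_r,\mathcal G)$, by duality, since a nonzero section of $\mathcal G^\vee$ would give a nonzero invariant at $x_r$. Hence $H^1_c(\Delta_r^*,\mathcal G)$ has dimension $\operatorname{dimtot}V$ or $0$.

*Step 2. The open disc.* By base change,
$$T(V)_\xi=\varinjlim_rR\Gamma_c(\Delta_r^*,\mathcal G)[1].$$
For $r<r'$, the closed subset $\Delta_{r'}-\Delta_r$ of $\Delta^*_{r'}$ is connected and not proper. So $\mathcal G$ has no nonzero section with proper support on it, and the transition maps on $H^1_c$ are injective. Thus $T(V)_\xi$ is concentrated in degree zero, of dimension $\operatorname{dimtot}V$ or $0$. The second case is excluded by 2.4, because $Y$ has only one point.

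By dévissage, $T$ maps $\mathrm{Rep}(I)$ to $\mathrm{Rep}(\Pi_G)$, and the rank formula holds.

*Step 3. Essential surjectivity.* The functor $T$ commutes with filtered colimits and has finite amplitude. Every smooth representation is a union of finite dimensional ones, so $T$ is t-exact by Step 2.

Let $W\in\mathrm{Rep}(\Pi_G)$, and write $W=T(A)$ by 2.4. As $T$ is t-exact and conservative, $A$ is a smooth representation placed in degree zero. Every finite dimensional subrepresentation $V$ of $A$ satisfies
$$\dim V\le\operatorname{dimtot}V=\dim T(V)\le\dim W.$$
So $A$ is finite dimensional.

*Step 4. General coefficients.* The functor $T$ commutes with extension of scalars. Since $\lambda$ is nilpotent in $\Lambda$, a complex of $\Lambda$-modules is free of rank $r$ in degree zero if and only if its derived reduction modulo $\lambda$ is. The theorem now follows from 2.4 and the case of a field. ∎

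## 3. Application to Thom–Sebastiani type theorems

**Definition 3.1.** Let $C$ be the completed algebraic closure of $k((t))$, and let
$$M=\{(x,y)\in\Delta_C\times\Delta_C:\ a(x,y)=t\}$$
be the Milnor fibre of the group law. The *local convolution* of $V_1,V_2\in\mathrm{Rep}(I)$ is the representation of $I$
$$V_1*_GV_2=H^1(M,j_!V_1\boxtimes j_!V_2).$$

Suppose that $G$ is the formal completion of an algebraic group. By [Be2, §3], the stalk of the nearby cycles of a constructible sheaf at a closed point is the cohomology of the tube of that point. So $V_1*_GV_2$ is then the product $R^1\Psi_a(j_!V_1\boxtimes j_!V_2)_{(0,0)}$ of [Il, 3.8, 4.12].

**3.2.** The constant objects form an ideal for $*_!$, by base change. So the quotient $D(\eta)$ is symmetric monoidal, with product $\phi(j_!A_1*_!j_!A_2)$. By 1.3, the equivalence $j'^*\mathcal Fj_!$ is symmetric monoidal.

This product uses cohomology with compact supports, while 3.1 uses ordinary cohomology. The next proposition shows that the difference between them is constant.

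**Proposition 3.3.** *Let $V_1,V_2\in\mathrm{Rep}(I)$, and put $K=j_!V_1\boxtimes j_!V_2$. The map $a_!K\to a_*K$ induces an isomorphism*
$$\phi(a_!K)\simeq R\Gamma(M,K).$$

*Proof.* Use the coordinates $(x,z)$ on $B\times B$, where $z=a(x,y)$. Let $\iota$ be the inversion of $G$, and put $W=V_1\otimes\iota^*V_2$.

*Step 1. For some $N\ge2$, $K$ is isomorphic to $x^*W$ on the locus $x\ne0$, $|z|\le|x|^N$.*

The space $\eta\times\eta$, with coordinates $(y,y')$, is the punctured open disc over $k((y'))$. The diagonal is a rational point of it. The two inverse images of $V_2$ agree at this point, and its local ring is henselian. So they agree on a neighbourhood $|y-y'|\le|y'|^N$. Now take $y'=\iota(x)$. Then $|y'|=|x|$ and $|y-y'|\le|z|$, which proves the claim.

*Step 2. The cone $Q$ of $a_!K\to a_*K$ is constant.*

By the proof of 2.4, it suffices to show that $(\mathcal FQ)_\xi=0$ for $\xi\in Y(C)$. Choose a subfield $F=k((\varpi))$ of $C$. By 1.1 we may form $Q$ over $F$. Restrict it to a disc $\Delta_\rho$, over which $a$ is the projection $\Delta\times\Delta_\rho\to\Delta_\rho$.

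Let $e_r:\Delta_r\to\Delta$ be the open immersion, and let $P_r$ be the cone of $e_{r!}\Lambda\to\Lambda$. The sheaves $K\otimes x^*e_{r!}\Lambda$ have proper support over $\Delta_\rho$, and their colimit is $K$. Hence
$$Q|\Delta_\rho=\varinjlim_r\,a_*(K\otimes x^*P_r).$$
If $r^N\ge\rho$, then $K\otimes x^*P_r\simeq x^*(j_!W\otimes P_r)$ by Step 1. By smooth base change, its direct image comes from $\operatorname{Spa}F$. So $R\Gamma_c(\Delta_{\rho,C},Q\otimes\mathcal L_\xi)=0$ for $\rho$ close to $1$, by 2.3. Taking the colimit over $\rho$ gives $(\mathcal FQ)_\xi=0$.

*Step 3. End of proof.* By 2.2, $i^*a_*K=c_*a_*K=0$. With Step 2 this gives
$$\phi(a_!K)\simeq\phi(a_*K)=j^*a_*K.$$
The last object is the derived limit of the complexes of $I$-modules $R\Gamma(M_r,K)$, where $M_r\subset M$ is the disc $|x|\le r$. To identify it with $R\Gamma(M,K)$, it suffices to show that this system is eventually constant.

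For $r$ close to $1$, we have $K\simeq x^*W$ on the annulus $r\le|x|\le r'$. Restriction from this annulus to the circle $|x|=r$ is an isomorphism on the cohomology of $x^*W$. Indeed, a Galois extension of $k((x))$ trivializing $W$ defines a cover of the annulus by an annulus. This reduces us to constant coefficients, where the assertion is standard. The Mayer–Vietoris sequence then gives $R\Gamma(M_{r'},K)\simeq R\Gamma(M_r,K)$. ∎

**Theorem 3.4.** *For $V_1,V_2\in\mathrm{Rep}(I)$, the convolution $V_1*_GV_2$ belongs to $\mathrm{Rep}(I)$, and there is a functorial isomorphism*
$$T(V_1*_GV_2)\simeq T(V_1)\otimes T(V_2).$$
*Give $*_G$ the constraints induced by those of $*_!$ through $V\mapsto j_!V[1]$. Then $T$ is an equivalence of symmetric monoidal categories from $(\mathrm{Rep}(I),*_G)$ to $(\mathrm{Rep}(\Pi_G),\otimes)$.*

*Proof.* By 3.2 and 3.3,
$$T(V_1)\otimes T(V_2)\simeq j'^*\mathcal F(j_!V_1[1]*_!j_!V_2[1])\simeq T(R\Gamma(M,K)[1]).$$
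The left hand side is in $\mathrm{Rep}(\Pi_G)$. By 2.4 and 2.5, $R\Gamma(M,K)[1]$ is therefore in $\mathrm{Rep}(I)$, and equals $V_1*_GV_2$. Compatibility with the constraints follows from 3.2. ∎

In particular every object has a dual for $*_G$, and
$$\operatorname{dimtot}(V_1*_GV_2)=\operatorname{dimtot}V_1\cdot\operatorname{dimtot}V_2,$$
as in [Il, 5.12] for the additive law. By Tannaka duality, $(\mathrm{Rep}(I),*_G)$ determines $\Pi_G$ up to isomorphism.

Let $\mathbf G$ be a smooth one-dimensional $k$-group with formal group $G$. Let $X$ be smooth over $k$ of dimension $m+1$, and let $f:X\to\mathbf G$ have an isolated critical point $x$ above the origin. Put
$$H(f)=T(R^m\Phi_f(\Lambda)_x)\in\mathrm{Rep}(\Pi_G).$$

**Corollary 3.5.** *The rank of $H(f)$ is the Milnor number of $f$ at $x$. For two such germs $f_1$, $f_2$, let $f_1\oplus_{\mathbf G}f_2$ be the composite of $f_1\times f_2$ with the group law. There is a $\Pi_G$-equivariant isomorphism*
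$$H(f_1)\otimes H(f_2)\simeq H(f_1\oplus_{\mathbf G}f_2).$$

*Proof.* The first assertion follows from 2.5 and Deligne's formula [SGA7, XVI 2.4]. By [Il, 4.12], the vanishing cycles of $f_1\oplus_{\mathbf G}f_2$ are the local convolution of those of $f_1$ and $f_2$. Apply 3.4. ∎

## 4. Dependence on the group law

In this section the coefficients are $\mathbf F_p$, and cohomology is taken for the v-topology. On locally spatial diamonds it agrees with étale cohomology [Sch, §14]. In particular $H^*(Y,\mathbf F_p)=H^*(\Pi_G,\mathbf F_p)$.

**Lemma 4.1.** *We have $R\Gamma(S,\mathbf F_p)=\mathbf F_p$.*

*Proof.* By the Artin–Schreier sequence, it suffices to show that $R\Gamma(S,\mathcal O)=k$. Consider the Čech nerve of $\operatorname{Spd}k((t))\to S$. Its term of degree $m$ is a product of punctured perfectoid open discs over a perfectoid field, so it has no higher $\mathcal O$-cohomology.

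The functions on it are the series $\sum a_\nu t_0^{\nu_0}\cdots t_m^{\nu_m}$, with $a_\nu\in k$ and $\nu\in\mathbf Z[1/p]^{m+1}$, such that every linear form in $\nu$ with positive coefficients tends to $+\infty$ on the support. Taking the coefficient of $t_0^0$ preserves this condition. It is a contracting homotopy of the augmented Čech complex. ∎

**Theorem 4.2.** *If $G$ has finite height $h$, then $H^i(\Pi_G,\mathbf F_p)$ is one-dimensional for $i=0$ and $i=h+1$, and zero otherwise.*

*Proof.* Take for $E$ the unramified extension of $\mathbf Q_p$ of degree $h$, and $n=1$. We compute the direct image of $\mathbf F_p$ under $Y\to S$ after pulling back to a point $\operatorname{Spa}C$ as in 1.2 (b), so that $Y_C=\Omega/E$.

Put $N_m=p^{-m}\mathcal O_E$ for $m\in\mathbf Z$. For $m\ge1$ let
$$U_m=\{z:\ |z|\le|p|^{-m},\ \ |z-e|\ge|p|^{m-1/2}\text{ for all }e\in N_m\}.$$
This is a closed disc from which open discs indexed by $N_m/N_{-m}$ have been removed. The quotients $U_m/N_m$ form an increasing open cover of $\Omega/E$.

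*Step 1. The cohomology of $U_m$.* Let $\operatorname{Spa}(K,K^+)$ be a geometric point over $C^\sharp$, and let $A$ be the affinoid algebra of $U_m$ over $K$. The cohomology of $U_m$ over this point is that of $\operatorname{Spec}A$ [Hu1, 3.2]. It vanishes in degrees $\ge2$ [Be1, 6.1]. As $A$ is a principal ideal domain, a choice of $p$-th root of unity gives $H^1=A^\times/p$.

Every unit of $A$ is the product of a constant, of powers of the functions $z-e$ (one for each removed disc), and of a unit $1+g$ with $|g|<1$. The exponents define an $N_m$-equivariant surjection
$$A^\times/p\to P_m:=\mathbf F_p[N_m/N_{-m}].$$
Restriction from $U_{m+1}$ to $U_m$ corresponds to the map $P_{m+1}\to P_m$ sending $[e]$ to $[e]$ if $e\in N_m$, and to $0$ otherwise.

Let $|g|<1$ on $U_{m+3}$. By its Mittag-Leffler decomposition, $g$ differs on $U_m$ from a constant by a function of norm at most $|p|^3$. So $1+g$ is a $p$-th power on $U_m$. Thus the kernel of the surjection onto $P_{m+3}$ is killed by restriction to $U_m$.

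Now let $Z$ be a strictly totally disconnected perfectoid space over $C$, and put $\mathcal C=C^0(|Z|,\mathbf F_p)$. Global sections of étale sheaves on $Z$ are exact. Hence assertions about the maps
$$\mathcal C\otimes H^b(U_m,\mathbf F_p)\to H^b(U_{m,Z},\mathbf F_p)$$
can be checked at geometric points of $Z$. By the above, their kernels and cokernels are killed by three steps of restriction. So the pro-system $(H^b(U_{m,Z},\mathbf F_p))_m$ is isomorphic, compatibly with the group actions, to $\mathcal C$ for $b=0$ and to $(\mathcal C\otimes P_m)_m$ for $b=1$. It is zero for $b>1$.

*Step 2. The quotient by $N_m$.* Consider the Hochschild–Serre spectral sequences
$$E_2^{ab}=H^a(N_m,H^b(U_{m,Z},\mathbf F_p))\Rightarrow H^{a+b}(U_{m,Z}/N_m,\mathbf F_p).$$
The mod $p$ cohomology of $N_{m+1}\simeq\mathbf Z_p^h$ is the exterior algebra on its $H^1$, and $N_m=pN_{m+1}$. So restriction from $N_{m+1}$ to $N_m$ is zero in positive degrees. Hence the row $b=0$ is pro-zero except for $a=0$.

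By Shapiro's lemma, $H^a(N_m,P_m)=H^a(N_{-m},\mathbf F_p)$, and the transition map is the corestriction from $N_{-m-1}$ to $N_{-m}$. By Poincaré duality, this map is dual to restriction in degree $h-a$. So it is an isomorphism for $a=h$ and zero otherwise.

Only $E_2^{00}$ and $E_2^{h1}$ survive as pro-systems, and both are pro-constant with value $\mathcal C$. Passing to the derived limit over $m$, we get
$$H^i(Y_Z,\mathbf F_p)\simeq\begin{cases}C^0(|Z|,\mathbf F_p)&\text{if }i=0,h+1,\\0&\text{otherwise,}\end{cases}$$
functorially in $Z$.

*Step 3. Descent.* By Step 2, the higher direct images of $\mathbf F_p$ under $Y\to S$ are rank one local systems in degrees $0$ and $h+1$, and vanish in other degrees. They are constant, since every finite étale cover of $S$ splits [SW, 16.3]. We conclude by 4.1 and the Leray spectral sequence. ∎

**Proposition 4.3.** *If $G$ is additive, every $p$-adic Lie quotient of $\Pi_G$ is finite.*

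*Proof.* Let $I^1$ be the ramification subgroup of $I$ of upper index one. We first check that $\Pi_G$ is a quotient of $I/I^1$, in agreement with [La, 2.4.3].

Take $E=\mathbf F_p((\pi))$ and $n=1$. Then $B'$ is the cokernel of $1-\pi\varphi$ on functions on the punctured open $\pi$-disc, where $\varphi$ raises the coefficients to the power $p$. The constant functions give a homomorphism $\mathbf A^1\to B'$.

Let $\xi\in C$. A solution of $(1-\pi\varphi)f=\xi$ can have no polar part, as its coefficients would not tend to zero. So the only candidate is $\sum_{i\ge0}\xi^{p^i}\pi^i$, and it converges exactly when $|\xi|\le1$. Thus the kernel of $\mathbf A^1\to B'$ is the closure of the closed unit disc.

Putting $s=1/\xi$, we obtain a v-cover $\operatorname{Spd}k((s))\to Y$. Its geometric fibres are the closures of the discs $|s'-s|\le|s|^2$. They are connected, so $\mathrm{Gal}_{k((s))}\to\Pi_G$ is surjective. A finite Galois extension of $k((s))$ which comes from $Y$ splits over such a disc. This is the classical criterion for its ramification group of upper index one to be trivial [De, Appendice]. The claim follows.

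By [De], $I/I^1$ is isomorphic to the corresponding quotient of the Galois group of $W(k)[1/p]$. So a $p$-adic Lie quotient $H$ of $\Pi_G$ is the Galois group of a totally ramified extension of this field, whose ramification group of upper index one is trivial. By Sen's theorem [Se], the upper ramification groups of such an extension are open. Hence $H$ is finite. ∎

**Corollary 4.4.** *Let $G$ and $G'$ be one-dimensional formal groups over $k$. The following are equivalent:*

(i) *$G\simeq G'$;*

(ii) *$(\mathrm{Rep}(I),*_G)$ and $(\mathrm{Rep}(I),*_{G'})$ are equivalent $\Lambda$-linear symmetric monoidal categories;*

(iii) *$\Pi_G\simeq\Pi_{G'}$.*

*Proof.* Clearly (i) implies (ii), and (ii) implies (iii) by 3.4 and Tannaka duality. If $G$ has finite height, then $\Pi_G$ has an infinite $p$-adic Lie quotient, by 2.1 with $E=\mathbf Q_p$. By 4.3, the group $\Pi_G$ therefore detects whether the height is finite. By 4.2 it then determines the height. So (iii) implies (i). ∎

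## 5. The Lubin–Tate case

**5.1.** Let $E$ be a finite extension of $\mathbf Q_p$. Take $n=1$ and $k=\overline{\mathbf F}_q$, and write $D$ for the quaternion algebra $D_2$. For simplicity we assume that $\ell\nmid q+1$. Representations have coefficients in $L$, which we enlarge as needed, and we fix $\sqrt q\in L$.

The group $E^\times=\mathrm{Aut}(\mathcal O(1))$ acts on $B$ and $B'$, preserving $a$ and $\mathcal L$. The completed perfection of $k((t))$ is the tilt of the completion of $E^{\mathrm{ab}}$. The group of automorphisms of a geometric point $\bar\eta$ of $\eta$ which lift an element of $E^\times$ is the Weil group [FS, II.2, IV.7]:
$$1\to I\to W_E\to E^\times\to1.$$
So an $E^\times$-equivariant object of $\mathrm{Rep}(I)$ is a representation of the abstract group $W_E$ which is continuous on $I$. By transport of structure, $*_G$ is a symmetric monoidal structure on these representations. The functor $T$ identifies them with the $E^\times$-equivariant local systems on $Y$.

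The $D^\times$-torsor $\mathcal M\to Y$ of 2.1 is $E^\times$-equivariant. A finite dimensional smooth representation $\rho$ of $D^\times$ thus defines an equivariant local system $\mathcal W_\rho$ on $Y$. Put
$$\Sigma(\rho)=T^{-1}(\mathcal W_\rho).$$
By 3.4 and (2.1.1), $\Sigma$ is a fully faithful symmetric monoidal functor:
$$\Sigma(\rho_1\otimes\rho_2)\simeq\Sigma(\rho_1)*_G\Sigma(\rho_2).\tag{5.1.1}$$

Of the two normalizations of the reciprocity map, we choose the one for which $\Sigma(\chi\circ\mathrm{Nrd})=\chi$ for characters $\chi$ of $E^\times$. Both $\Sigma$ and $*_G$ commute with twisting by such characters. For $\rho$ irreducible of dimension $>1$, let $\sigma(\rho)$ be the Langlands parameter of its Jacquet–Langlands transfer to $\mathrm{GL}_2(E)$.

**Theorem 5.2.** *For $\rho$ irreducible of dimension $>1$, we have $\Sigma(\rho)\simeq\sigma(\rho)(\tfrac12)$.*

*Proof.* After twisting, we may assume that $\rho$ has finite image. Choose a stable $R$-lattice in $\rho$. Let $\mathcal W$ be the corresponding local system, and let $V=T^{-1}(\mathcal W)$. Write $\mathcal W_m$, $V_m$ for their reductions modulo $\lambda^m$, and put $A=\mathcal F'j'_!\mathcal W_m$.

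*Step 1. Fourier inversion.* The stalk of $A$ at $0$ is $R\Gamma_c(Y_C,\mathcal W_m)$. By 2.1, $Y_C$ is the quotient of the punctured $u$-disc by $D^1$. This group has pro-order prime to $\ell$. It acts trivially on the cohomology of the punctured disc, since it fixes the Kummer class of $u$. It has no nonzero invariants in $\rho$. Hence $i^*A=0$.

The objects $j'_!\mathcal W_m$ and $\mathcal F(j_!V_m[1])$ differ by an object supported at $0$. So their images under $\mathcal F'$ differ by a constant object. By 1.2 (b), $c'_!\Lambda=\Lambda(-1)[-2]$, with the usual action of $W_E$. Also $[-1]^*$ is isomorphic to the identity on equivariant objects. Thus 1.3.1 and (2.2.1) give
$$V_m(-1)[-1]\simeq A_{\bar\eta}=R\Gamma_c(Y_C,\mathcal W_m\otimes\mathcal L_{\bar\eta}).\tag{5.2.1}$$

*Step 2. The Drinfeld tower.* The $E$-torsor defining $\mathcal L_{\bar\eta}$ on $Y_C$ is $\Omega\to\Omega/E$. It classifies the lifts to $\mathcal E$ of the section $\bar\eta$ of $\mathcal O(1)$. Such a lift and the given section of $\mathcal E$ form a modification $\mathcal O^2\hookrightarrow\mathcal E$ at $C^\sharp$, with $\mathcal E$ fibrewise isomorphic to $\mathcal O(1/2)$.

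This is the modular description of $\Omega$. In it, $E$ acts as a maximal unipotent subgroup $N$ of $\mathrm{GL}_2(E)$, and the inverse image of $\mathcal M$ is the Drinfeld tower at infinite level ([SW, 24], [FS, IX.7]).

Compactly supported cohomology of a quotient by $N$ is computed by coinvariants, which are exact here. So (5.2.1) becomes
$$V_m(-1)[-1]\simeq R\Gamma_c(\Omega,\mathcal W)_{N,\theta}\otimes_RR/\lambda^m,\tag{5.2.2}$$
where $\theta=\psi^{\pm1}$ and the subscript denotes twisted coinvariants. As usual, $R\Gamma_c(\Omega,\mathcal W)$ is the colimit of the $\lambda$-adic compactly supported cohomologies of the affinoid open subsets of $\Omega$.

By Carayol's theorem ([Ca], [Ha]; see [FS, IX.7] for this formulation),
$$H^1_c(\Omega,\mathcal W)[1/\ell]\simeq\pi\otimes\sigma'(-\tfrac12)$$
as a representation of $\mathrm{GL}_2(E)\times W_E$. Here $\pi$ is irreducible supercuspidal. Depending on conventions, either $\sigma'=\sigma(\rho)$ for all $\rho$, or $\sigma'=\sigma(\rho)^\vee$ for all $\rho$. Put $P=H^1_c(\Omega,\mathcal W)_{N,\theta}$. By existence and uniqueness of Whittaker models, $P[1/\ell]\simeq\sigma'(-\tfrac12)$.

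*Step 3. Passage to the limit.* The $R$-module $H^2_c(\Omega,\mathcal W)_{N,\theta}$ is a quotient of a stalk of $\mathcal W(-1)$, so it is finitely generated. It vanishes modulo $\lambda$ by (5.2.2), hence it is zero. Then (5.2.2) shows that $P$ is torsion free, and that $P/\lambda^m\simeq V_m(-1)$.

The divisible part of $P$ is a $W_E$-stable subspace of the irreducible representation $P[1/\ell]$. It is not the whole space, since $V_m\ne0$. So it is zero, and $P$ is a lattice, as $R$ is complete. Therefore $P\simeq V(-1)$ and $\Sigma(\rho)\simeq\sigma'(\tfrac12)$. Since $\Sigma$ commutes with twisting by characters, $\sigma'=\sigma(\rho)$. ∎

**Corollary 5.3.** *Let $\sigma_1$, $\sigma_2$ be irreducible smooth two-dimensional representations of $W_E$. Then $\sigma_1*_G\sigma_2$ is given by (0.3). In particular it is semisimple and multiplicity free, and all its constituents have dimension at most two.*

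*Proof.* Write $\sigma_i=\sigma(\rho_i)$. The centre of $D^\times$ acts by a character on $\rho_1\otimes\rho_2$, so this representation is semisimple. By Schur's lemma, $\chi\circ\mathrm{Nrd}$ occurs in it at most once, and occurs exactly when $\sigma_2\simeq\sigma_1^\vee\otimes\chi$.

Let $\rho$ be irreducible of dimension $>1$, with the same central character as $\rho_1\otimes\rho_2$. By Prasad's theorem ([Pr1], and [Pr2] for $p=2$), $\rho$ occurs at most once, and occurs exactly when $\varepsilon(\sigma_1\otimes\sigma_2\otimes\sigma(\rho)^\vee)=-1$. Apply (5.1.1) and 5.2, and twist by $(-1)$. ∎

**Remark 5.4.** Taking ranks in 5.2 gives $\dim\rho=2+\operatorname{sw}(\sigma(\rho)|I)$. This is the relation with the quaternion algebra observed in [AL].

## References

[AL] J. Anschütz, A.-C. Le Bras, *A Fourier transform for Banach–Colmez spaces*, arXiv:2111.11116.

[Be1] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

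[Be2] V. Berkovich, *Vanishing cycles for formal schemes II*, Invent. Math. 125 (1996).

[Ca] H. Carayol, *Non-abelian Lubin–Tate theory*, in Automorphic forms, Shimura varieties, and L-functions II, Academic Press, 1990.

[De] P. Deligne, *Les corps locaux de caractéristique p, limites de corps locaux de caractéristique 0*, in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[Fu] L. Fu, *A Thom–Sebastiani theorem in characteristic p*, Math. Res. Lett. 21 (2014).

[Ha] M. Harris, *Supercuspidal representations in the cohomology of Drinfel'd upper half spaces; elaboration of Carayol's program*, Invent. Math. 129 (1997).

[Hu1] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.

[Hu2] R. Huber, *Swan representations associated with rigid analytic curves*, J. reine angew. Math. 537 (2001).

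[Il] L. Illusie, *Around the Thom–Sebastiani theorem*, with an appendix by W. Zheng, arXiv:1604.07004.

[La] G. Laumon, *Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil*, Publ. Math. IHÉS 65 (1987).

[Pr1] D. Prasad, *Trilinear forms for representations of GL(2) and local ε-factors*, Compositio Math. 75 (1990).

[Pr2] D. Prasad, *Relating invariant linear form and local epsilon factors via global methods*, Duke Math. J. 138 (2007).

[Ri] C. Riehm, *The norm 1 group of a 𝔭-adic division algebra*, Amer. J. Math. 92 (1970).

[RL] A. Rojas-León, *Local convolution of ℓ-adic sheaves on the torus*, arXiv:1106.1398.

[Sch] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.

[Se] S. Sen, *Ramification in p-adic Lie extensions*, Invent. Math. 17 (1972).

[SGA7] P. Deligne, N. Katz, *Groupes de monodromie en géométrie algébrique II*, Lecture Notes in Math. 340, Springer, 1973.

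[ST] M. Sebastiani, R. Thom, *Un résultat sur la monodromie*, Invent. Math. 13 (1971).

[SW] P. Scholze, J. Weinstein, *Berkeley lectures on p-adic geometry*, Ann. of Math. Studies 207, 2020.
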